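\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\T{\mathbb T}\def\Z{\mathbb Z}\def\d{{\rm d}}
\def\cC{\mathcal C}\def\cO{\mathcal O}\def\cL{\mathcal L}\def\cU{\mathcal U}
\def\fc{\mathfrak c}\def\bb{\mathbf b}\def\bg{\mathbf g}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Stationary solutions, pure phases and the mass gap\\ of the low temperature $\Phi^4_3$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that at low temperature the periodic $\Phi^4_3$ measures converge in the infinite volume limit to the mean of two pure phases. Each phase has nonzero magnetization, satisfies all Osterwalder--Schrader axioms and has a mass gap. In two dimensions, massive pure phases were constructed by Glimm, Jaffe and Spencer in 1976. In three dimensions, long range order and Peierls bounds were known, but the mass gap was not. We use no cluster expansion. The estimates are proved for stationary solutions of the stochastic quantization equation on the whole time axis and are then read off at a single time. The noiseless equation has many stationary solutions, and we restore uniqueness by conditioning on a censored noisy observation of the field.
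\end{abstract}

\section{Introduction}

The $\Phi^4_3$ model is the basic example of an interacting Euclidean quantum field in three dimensions, and it is a continuum counterpart of the Ising ferromagnet. This paper concerns its two-phase regime. Formally, the model is the probability measure proportional to
\begin{equation*}
\exp\Big\{-\frac1\epsilon\int\Big(\frac12|\nabla\phi|^2+\frac14(\phi^2-1)^2\Big)\d x\Big\}\,\d\phi ,
\end{equation*}
where the temperature $\epsilon>0$ is small. It is the invariant measure of the singular SPDE
\begin{equation}\label{eq:formal}
\partial_t\Phi=\Delta\Phi-\Phi^3+\Phi+\infty\,\Phi+\sqrt{2\epsilon}\,\xi ,
\end{equation}
where $\xi$ is space-time white noise. Since the potential has two nondegenerate minima, one expects two pure phases on $\R^3$, concentrated near $\pm1$, each with exponentially decaying correlations. We prove this.

The single-phase regime is well understood. After the stability estimate of Glimm and Jaffe \cite{GJ}, Feldman and Osterwalder \cite{FO} and Magnen and S\'en\'eor \cite{MS} constructed the weakly coupled single-well theory in infinite volume, with a mass gap; see also \cite{BFS}. Eq.~\eqref{eq:formal} was solved by Hairer \cite{H} and by Catellier and Chouk \cite{CC}, and a priori bounds were obtained in \cite{MW,MoW}. Gubinelli and Hofmanov\'a \cite{GH} used it to construct subsequential infinite volume limits at every coupling, leaving aside rotation invariance and clustering. Duch, Hairer, Yi and Zhao \cite{DHYZ} obtained both properties at high temperature, by showing that any two solutions driven by the same noise approach each other exponentially fast.

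Much less is known in the two-phase regime. In two dimensions, Glimm, Jaffe and Spencer proved the phase transition \cite{GJS1}, and then constructed the massive pure phases by an expansion about mean field theory \cite{GJS2}. In three dimensions, Fr\"ohlich, Simon and Spencer \cite{FSS} proved long range order. The closest work to ours is that of Chandra, Gunaratnam and Weber \cite{CGW}, who established a Peierls bound and surface order large deviations for the magnetization. These results show that the symmetry is broken, but they do not control truncated correlations within a phase. Results for lattice models, such as \cite{DGR}, give no bounds that survive the continuum limit. To our knowledge, the three-dimensional analogue of the theorem of \cite{GJS2} has remained open.

Our starting point is the method of Liu, Tang and Zhang \cite{LTZ} for SPDEs with locally monotone coefficients. It has two parts. First, the difference of two solutions contracts up to a random factor, and for small noise this factor has exponential moments too small to spoil the contraction. Pulling the initial time back to $-\infty$ then gives a unique stationary solution. Second, large deviations are proved for this stationary solution, by means of the skeleton equation on the whole time axis, and pass to the invariant measure by evaluation at one time. No quasi-potential is needed, in contrast with the treatment of the single-well $\Phi^4_3$ measure on a fixed torus in \cite{KM}. As noted in \cite{LTZ}, the method requires the noiseless equation to have only one stationary solution. This fails for \eqref{eq:formal}, but we show that it holds after a suitable conditioning, and we carry out both parts uniformly in the volume.

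\subsection{Setting and concepts}

By a \emph{torus} of side $L$ we mean $\T=\R^3/LO\Z^3$, where $O$ is an orthogonal matrix and $LO\Z^3\subset\Z^3$. The usual case is $O=\mathrm{Id}$ and $L\in\mathbb N$. Distributions on $\T$ are viewed as periodic distributions on $\R^3$. We write $\tau_x\phi=\phi(\cdot+x)$ and $\cC^\alpha=B^\alpha_{\infty,\infty}$, and $B(x,d)$ is a closed ball. A \emph{local function} has the form $F=\psi(\phi(g_1),\dots,\phi(g_k))$, with $\psi$ bounded and Lipschitz and $g_i\in C_c^\infty(\R^3)$.

Put $\sigma=\sqrt{2\epsilon}$. Let $\xi_\delta$ and $f_\delta$ denote spatial mollifications at scale $\delta$ by a fixed smooth, nonnegative, radial kernel of compact support. The precise form of \eqref{eq:formal}, with an additional forcing $f$, is the limit as $\delta\to0$ of
\begin{equation}\label{eq:moll}
\partial_t\Phi_\delta=\Delta\Phi_\delta-\Phi_\delta^3+\Big(1+\frac{3\sigma^2\mathfrak a}{\delta}-9\sigma^4\mathfrak b\log\frac1\delta\Big)\Phi_\delta+f_\delta+\sigma\xi_\delta .
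\end{equation}
The standard constants $\mathfrak a,\mathfrak b>0$ do not depend on $\epsilon$ or on the torus. We use the following known facts, which hold for every $\epsilon>0$ and every torus.

\begin{enumerate}
\renewcommand{\labelenumi}{[A\theenumi].}
\item (Dynamics \cite{H,CC,MW,HMt,HSc}.) For $f=0$ and initial data in $\cC^{-5/8}$, the solutions of \eqref{eq:moll} converge in probability, as distributions in space and locally uniformly in time. The limit is a Markov process with a unique invariant measure $\mu_\T$, the \emph{$\Phi^4_3$ measure on $\T$}.

\item (Lattice approximation \cite{HM,GH}; see also \cite{HSt}.) On the cubic grid of mesh $2^{-k}L$ in $\T$, consider the nearest neighbour equation
\[
\d\Phi_k=(\Delta_k\Phi_k-\Phi_k^3+C_k\Phi_k)\,\d t+\sigma\,\d W_k .
\]
For suitable constants $C_k$, its stationary solution converges in law, jointly with its noise, to the stationary process of [A1]. The convergence is locally uniform in time after testing against finitely many smooth functions. (The convergence of the dynamics is in \cite{HM}, and the tightness of the lattice measures at every coupling is in \cite{GH}.)

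\item (Reflection positivity and Gaussian domination \cite{FSS}, which pass to the limit in [A2].) The measure $\mu_\T$ is reflection positive in the coordinate planes of $\T$. For every smooth vector field $\bg$ on $\T$,
\begin{equation}\label{eq:GD}
\mu_\T\big(e^{\phi(\dv\bg)/\epsilon}\big)\le e^{\|\bg\|_{L^2}^2/(2\epsilon)} .
\end{equation}
\end{enumerate}
We also use the convergence of the usual stochastic objects, which is stated as [A4] in Appendix~\ref{sec:app}. By uniqueness, $\mu_\T$ is even and translation invariant, and rotating the torus rotates the measure.

Next we introduce the conditioned equations. Let $\ell$ be the reciprocal of a large integer, fixed in Lemma~\ref{lem:step} independently of $\epsilon$. The \emph{sites} of $\T$ are the points of $\ell\Z^3$ modulo periods. Fix $0\le\rho\in C_c^\infty((-1,1)^3)$ with $\sum_{k\in\Z^3}\rho(\cdot-k)=1$. For a site $y$ put
\[
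\chi_y=\rho\big((\cdot-y)/\ell\big),\qquad \phi_y=\ell^{-3}\phi(\chi_y).
\]
Thus $\sum_y\chi_y=1$, and $\phi_y$ is an average of $\phi$ near $y$. Set $M=24$. A potential $U\in C^2(\R)$ is \emph{admissible} if it is bounded below and
\begin{equation}\label{eq:adm}
|U'|\le M,\qquad 0\le U''\le M,\qquad U''\ge2\ \text{ on }[-0.8,0.8].
\end{equation}
For a family $U=(U_y)$ of admissible potentials, let
\[
\cU(\phi)=\ell^3\sum_yU_y(\phi_y),\qquad \mu_\T^U\propto e^{-\cU/\epsilon}\mu_\T .
\]
The \emph{conditioned equation} is \eqref{eq:formal} with the forcing
\begin{equation}\label{eq:force}
f(t,x)=-\sum_y\chi_y(x)\,U_y'(\Phi(t)_y).
\end{equation}
Solutions are defined in Section~\ref{sec:sol}.

\subsection{Main results}

The first result says that the conditioned equation has one stationary solution, and that this solution depends locally on the data.

\begin{theorem}\label{thm:stat}
There are positive constants $\epsilon_0,L_0,d_0,m_1,C$ such that the following holds for $\epsilon<\epsilon_0$ and tori of side at least $L_0$. For every admissible $U$, the conditioned equation has a pathwise unique solution on $\R\times\T$. It is stationary, with law $\mu^U_\T$ at each time.

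Let $\Phi,\Phi'$ be these solutions for $(\T,U)$ and $(\T',U')$. Suppose that their noises agree on $\R\times B(x,d)$ and their potentials agree at the sites of $B(x,d)$, where $d\ge d_0$. If $\T\neq\T'$, suppose also that both sides are at least $4d$. Then $\Phi-\Phi'$ is a continuous function near $\R\times\{x\}$, and
\begin{equation}\label{eq:loc}
\E\,|(\Phi-\Phi')(t,x)|\le Ce^{-m_1d},\qquad t\in\R .
\end{equation}
\end{theorem}

The second result is a large deviation upper bound for the unconditioned measure, uniform in the volume. A bound of this type was first proved in \cite{CGW} by a variational method. We derive it from the stationary solution.

\begin{theorem}\label{thm:LD}
Let $\cO$ be a weakly open subset of $\mathcal D'(\R^3)$ containing the constants $1$ and $-1$. There is $c>0$ such that, for all small $\epsilon$, all large tori and every set $D$ of sites,
\[
\mu_\T\big(\tau_y\phi\notin\cO\ \text{for all }y\in D\big)\le e^{-c|D|/\epsilon}.
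\]
\end{theorem}

Together they give the main theorem.

\begin{theorem}[Pure phases and mass gap]\label{thm:main}
There are $\epsilon_0,m>0$ such that for every $\epsilon<\epsilon_0$ there exist probability measures $\mu^+$ and $\mu^-$ on $\mathcal S'(\R^3)$, exchanged by $\phi\mapsto-\phi$, with the following properties.
\begin{description}
\item[(i)] $\mu_\T$ converges weakly to $\frac12(\mu^++\mu^-)$ as the side of $\T$ tends to infinity.
\item[(ii)] $\mu^\pm(\phi(g))=\pm\bar\phi_\epsilon\int g$, where $\bar\phi_\epsilon>0$ and $\bar\phi_\epsilon\to1$ as $\epsilon\to0$.
\item[(iii)] For all local functions $F,G$ and all $x\in\R^3$,
\[
\big|\mu^\pm(F\cdot G\circ\tau_x)-\mu^\pm(F)\mu^\pm(G)\big|\le C_{F,G}\,e^{-m|x|}.
\]
\item[(iv)] The moments of $\mu^\pm$ satisfy all Osterwalder--Schrader axioms, including invariance under the full Euclidean group. The reconstructed Hamiltonian has a simple eigenvalue $0$ and no spectrum in $(0,m)$.
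\end{description}
\end{theorem}

The constant $m$ does not depend on $\epsilon$. We do not prove that the gap tends to the classical mass $\sqrt2$, and we do not classify all infinite volume states.

\subsection{Key arguments and technical remarks}

\begin{itemize}
\item \textbf{Exponential estimates (Proposition~\ref{prop:exp}).}
Direct pathwise bounds on the growth of a difference of solutions are exponentials of high powers of the noise, which have no moments. We therefore analyse the equation only where the noise is small. Rescaling to length $r$ replaces $\epsilon$ by $\epsilon r$, so the noise is small near every point at some scale. There we apply the transformation of Jagannath and Perkowski \cite{JP}, together with an interior bound of the kind found by Moinat and Weber \cite{MoW}. The logarithm of the growth factor is then bounded by a number of bad cells, and this number has exponential moments. Counting arguments with a similar purpose appear in \cite{CLL,DHYZ}.

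\item \textbf{Stationary solutions (Theorems~\ref{thm:stat} and \ref{thm:LD}).}
An admissible potential removes the concave part of the double well, so the pull-back argument applies to the conditioned equation. Studying a tilted $\Phi^4_3$ measure through its own dynamics is an idea of Hairer and Steele \cite{HSt}. For the unconditioned equation, \eqref{eq:GD} makes the field nearly constant on most boxes, and the skeleton equation shows that the constant must be close to $\pm1$.

\item \textbf{Removing the conditioning (Theorem~\ref{thm:main}).}
We observe each $\phi_y$ with a small error and truncate the observation at $\pm0.9$. Given these \emph{labels}, the field has a law $\mu^U_\T$ with admissible $U$. Gaining convexity from a noisy observation is familiar from \cite{BB}, and gaining it by restriction to one well from \cite{GJS2,LMP}. Because of the truncation, most labels in the plus phase are exactly equal. We can then exchange two independent copies of the labels as in van den Berg \cite{vdB}, after cutting off their interactions at random distances in the manner of Edwards and Sokal \cite{ES}.
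\end{itemize}

\subsection{Organization}

Section~\ref{sec:pre} contains the local analysis and the exponential estimates. Sections~\ref{sec:stat} and \ref{sec:LD} prove Theorems~\ref{thm:stat} and \ref{thm:LD}. Section~\ref{sec:labels} studies the labels, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Appendix~\ref{sec:app} records the transformation of \cite{JP} and two facts about lattice sets.

\section{Preliminaries}\label{sec:pre}

\subsection{Definition of solutions}\label{sec:sol}

\begin{definition}\label{def:sol}
A solution on $\R\times\T$ is a random triple $(\Phi,\xi,f)$ with the following properties: $\xi$ is a white noise; $f$ is continuous and $|f|\le M$; and for every $t_0$ the solutions of \eqref{eq:moll} with $\Phi_\delta(t_0)=\Phi(t_0)$ converge to $\Phi$ on $(t_0,\infty)$ in the sense of {\rm[A1]}. It solves the conditioned equation if \eqref{eq:force} holds.
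\end{definition}

\begin{remark}\label{rem:glue}
This is a property of the law of the triple. Hence solutions can be coupled by prescribing any joint law of their noises and sampling each solution, conditionally independently, given its own noise. The comparisons below are pathwise and need no joint adaptedness.
\end{remark}

\begin{lemma}\label{lem:exist}
For admissible $U$, the conditioned equation has a stationary solution with law $\mu^U_\T$ at each time.
\end{lemma}

\begin{proof}
Let $\Phi$ be the stationary process of [A1], with noise $\tilde\xi=\partial_tW$, and define $f$ by \eqref{eq:force}. Then $-f$ is the $L^2$ gradient of $\cU$ at $\Phi$, and $|f|\le M$. On an interval $[t_0,t_1]$, change the measure by the density
\[
\mathcal D=\frac{e^{-\cU(\Phi(t_0))/\epsilon}}{\mu_\T(e^{-\cU/\epsilon})}\exp\Big\{\frac1\sigma\int_{t_0}^{t_1}\langle f,\d W\rangle-\frac1{2\sigma^2}\int_{t_0}^{t_1}\|f\|_{L^2}^2\,\d t\Big\}.
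\]
By Girsanov's theorem, $\xi=\tilde\xi-f/\sigma$ becomes a white noise. Convergence in probability is preserved, so $(\Phi,\xi,f)$ solves the conditioned equation on $[t_0,t_1]$.

On the lattice, the same change of measure produces a finite-dimensional gradient diffusion started from its invariant measure. The lattice densities are bounded in $L^2$, because $f$ is bounded and $\cU$ is bounded below. Their stochastic integrals involve a fixed number of Brownian motions and bounded continuous functions of the $\Phi(t)_y$. By [A2] and \cite{KP}, the densities therefore converge in law to $\mathcal D$, jointly with the fields. It follows that $\E[\mathcal D\,F(\Phi(t))]=\mu^U_\T(F)$ for all $t\in[t_0,t_1]$ and all local $F$. By the Markov property, the laws obtained on different intervals are consistent, and they extend to a stationary law on $\R$.
\end{proof}

\subsection{Technical lemmas}

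Let $Q_R=(-R^2,0]\times\{|x|<R\}$. For a cylinder $Q=I\times B$, write $\|g\|_{\alpha;Q}=\sup_{t\in I}\|g(t)\|_{\cC^\alpha(B)}$. We normalize the $\cC^{5/4}$ norm so that it dominates $\sup|g|+\sup|\nabla g|$. Locally, solutions will be written in the form
\begin{equation}\label{eq:nf}
\begin{aligned}
\Phi&=(1+c_5)v+S,\\
\partial_tv&=\Delta v-v^3+\theta v+(1+c_4)f+\bb\cdot\nabla v+\sum_{i=0}^3c_iv^i,
\end{aligned}
\end{equation}
with a constant $|\theta|\le1$ and with $|f|\le M$. The coefficients are defined for all $x\in\R^3$. Their \emph{size} is the supremum, over the time interval considered, of
\[
\|\bb\|_{\cC^{-1/8}}+\|S\|_{\cC^{-5/8}}+\sum_{i=0}^2\|c_i\|_{\cC^{-5/8}}+\sum_{i=3}^5\|c_i\|_{L^\infty}.
\]
Multiplication maps $\cC^\alpha\times\cC^\beta$ continuously to $\cC^\alpha$ when $\alpha<0<\alpha+\beta$. So all the products in \eqref{eq:nf} make sense for $v(t)\in\cC^{6/5}$.

\begin{lemma}\label{lem:schauder}
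Let $w$ be continuous with $\|w\|_{5/4;Q_{3/2}}<\infty$, and suppose that
\[
\partial_tw=\Delta w+\bb\cdot\nabla w+\sum_{i=0}^3a_iw^i\quad\text{in }Q_{3/2}.
\]
If $\sup_{Q_{3/2}}|w|$, $\|\bb\|_{-1/8;Q_{3/2}}$ and all $\|a_i\|_{-5/8;Q_{3/2}}$ are at most $A$, then $\|w\|_{5/4;Q_1}\le C(A)$. These functions $w$ are equicontinuous on $Q_1$.
\end{lemma}

\begin{proof}
Let $1\le s<s'\le3/2$, and let $\eta$ be a smooth cutoff between $Q_s$ and $Q_{s'}$. We have $\|w^i\|_{6/5}\le C(A)\|w\|_{6/5}$ for $1\le i\le3$. Hence, for an absolute $k$,
\[
\|(\partial_t-\Delta)(\eta w)\|_{-5/8}\le C(A)(s'-s)^{-k}\big(1+\|w\|_{6/5;Q_{s'}}\big).
\]
Since $5/4+5/8<2$, Duhamel's formula gives the same bound for $\|w\|_{5/4;Q_s}$. Interpolation between $L^\infty$ and $\cC^{5/4}$ and Young's inequality turn it into
\[
\|w\|_{5/4;Q_s}\le\tfrac12\|w\|_{5/4;Q_{s'}}+C(A)(s'-s)^{-25k}.
\]
The usual iteration over $s$ gives the first claim. The equation then bounds $\partial_tw$ in $\cC^{-3/4}$, and equicontinuity follows by interpolation.
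\end{proof}

The cubic term removes the need for an assumed bound on the supremum.

\begin{lemma}\label{lem:apriori}
There is an absolute constant $C_*$ with the following property. Let $v$ be continuous on $\overline Q_2$, with $\|v\|_{5/4;Q_2}<\infty$. If $v$ solves the equation in \eqref{eq:nf} with coefficients of size at most $1/2$, then $\|v\|_{5/4;Q_1}\le C_*$.
\end{lemma}

\begin{proof}
Let $D(t,x)=\min(2-|x|,\sqrt{t+4})$ and $\Lambda=\max D|v|$. By Lemma~\ref{lem:schauder} it suffices to bound $\Lambda$. Suppose that $\Lambda\to\infty$ along a sequence of solutions. Let the maximum be attained at $z_0$, put $\lambda=1/|v(z_0)|\le2/\Lambda$, and set
\[
\hat v(t,x)=\lambda v\big(z_0+(\lambda^2t,\lambda x)\big).
\]
Then $|\hat v(0)|=1$ and $|\hat v|\le2$ on $Q_{\Lambda/2}$. In the equation for $\hat v$, the drift is $O(\lambda^{7/8})$ in $\cC^{-1/8}$. For $i\le2$, the coefficient of $\hat v^i$ is $O(\lambda^{3-i-5/8})$ in $\cC^{-5/8}$. The coefficient of $-\hat v^3$ takes values in $[1/2,3/2]$.

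By Lemma~\ref{lem:schauder}, a subsequence converges locally uniformly to a bounded solution of $\partial_tu=\Delta u-au^3$ on $(-\infty,0]\times\R^3$, where $1/2\le a(t,x)\le3/2$ and $|u(0)|=1$. Comparison with the ODE gives $|u(0)|\le T^{-1/2}$ for every $T>0$, a contradiction.
\end{proof}

\begin{definition}
Let $R\ge4$. We say that $\Phi$ has an \emph{$R$-normal form at $z$} if \eqref{eq:nf} holds on $z+Q_{R+2}$ with coefficients of size at most $1/R$, the function $v$ is continuous, and $\|v\|_{5/4;z'+Q_1}\le C_*$ for all $z'\in z+\overline Q_R$.
\end{definition}

\subsection{Exponential estimates}

A \emph{cell of scale} $r=2^{-j}$, $j\ge0$, is a set
\[
(t_0,x_0)+(-r^2,0]\times[0,r)^3,\qquad (t_0,x_0)\in r^2\Z\times r\Z^3 .
\]
The associated rescaled field and rescaled white noise are
\[
r\,\Phi(t_0+r^2t,x_0+rx),\qquad r^{5/2}\xi(t_0+r^2t,x_0+rx).
\]
This rescaling preserves the form of \eqref{eq:moll}. It replaces $\sigma^2$ by $\sigma^2r$, $\delta$ by $\delta/r$, and $f$ by $r^3f$. It also replaces the constant $1$ by
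\[
\theta_r=r^2\big(1-9\sigma^4\mathfrak b\log(1/r)\big).
\]
Note that $\theta_1=1$, and that $|\theta_r|\le1$ for all $r\le1$ when $\epsilon$ is small.

\begin{proposition}\label{prop:cells}
Let $R\ge4$. There is $c_R>0$ such that, for small $\epsilon$ and $L\ge10R$, one can attach to every cell random coefficients and an event, ``the cell is $R$-good'', with the following properties.
\begin{description}
\item[(i)] Both are determined by the rescaled noise on $Q_{4R}$ and by an auxiliary random variable. The auxiliary variables of different cells are independent of each other and of everything else.
\item[(ii)] A cell of scale $r$ is bad, that is, not $R$-good, with probability at most $e^{-c_R/(\epsilon r)}$.
\item[(iii)] For any solution the following holds almost surely. If the cell is $R$-good, then the rescaled field has an $R$-normal form at every point of the rescaled cell, with these coefficients, with $\theta=\theta_r$ and with forcing $r^3f$. The coefficient $c_5$ is continuous.
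\end{description}
\end{proposition}

\begin{proof}
Extend the rescaled noise from $Q_{4R}$ to a white noise on $\R\times(\R/10R\Z)^3$, using an independent auxiliary noise. Apply Lemma~\ref{lem:JP} to this noise, with strength $\sigma\sqrt r$. Call the cell good if the limiting coefficients have size less than $1/R$ on $[-9R^2,0]$. This gives (i) and (ii).

Pass to a sequence $\delta\to0$ along which $\Phi_\delta$ and the coefficients converge almost surely. For small $\delta$ the two mollified noises agree on $Q_{3R}$, so the rescaled $\Phi_\delta$ satisfies \eqref{eq:nf} there, with some $v_\delta$ that is smooth in space. If the cell is good, the coefficients eventually have size less than $1/R$. Lemma~\ref{lem:apriori} then bounds $v_\delta$ on $z+Q_1$ for every $z\in Q_{2R}$. By equicontinuity and interpolation, a subsequence of $v_\delta$ converges locally in $\cC^{6/5}$, uniformly in time. Hence \eqref{eq:nf} and the bound $C_*$ pass to the limit on $Q_{2R}$. This set contains $z+Q_{R+2}$ for every $z$ in the rescaled cell.
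\end{proof}

For a cell $\fc$ of scale $1$, called a unit cell, let $N_\fc$ be the number of bad cells of all scales contained in $\fc$. Sums of the $N_\fc$ will play the role of the integrated local monotonicity coefficient in \cite{LTZ}. Write $\|g\|_*=\sup_x(1+|x|)^4(|g|+|\nabla g|)$.

\begin{proposition}\label{prop:exp}
\begin{description}
\item[(i)] Let $R\ge4$ and $\lambda>0$. For small $\epsilon$, $L\ge10R$ and every finite set $A$ of unit cells of $\R\times\T$,
\[
\E\exp\Big\{\lambda\sum_{\fc\in A}N_\fc\Big\}\le2^{|A|}.
\]
\item[(ii)] There is an absolute $C$ such that, for small $\epsilon$ and large $L$, every solution satisfies
\[
\|\Phi(t)(g)\|_{L^n(\P)}\le Cn\|g\|_*,\qquad n\ge1,\quad g\in\mathcal S(\R^3).
\]
\end{description}
\end{proposition}

\begin{proof}
(i) The cells of any one scale can be split into $K=K(R)$ classes, each consisting of cells with disjoint noise regions. Let $N_{\fc,j}$ count the bad cells among the $2^{5j}$ cells of scale $2^{-j}$ in $\fc$. By H\"older's inequality over the classes and independence within each class,
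\[
\log\E e^{sN_{\fc,j}}\le2^{5j}\exp\{Ks-c_R2^j/\epsilon\}.
\]
H\"older's inequality over $j$, with exponents $(j+1)(j+2)$, gives
\[
\log\E e^{sN_\fc}\le\sum_{j\ge0}2^{5j}\exp\big\{Ks(j+2)^2-c_R2^j/\epsilon\big\}.
\]
For fixed $s$, this tends to $0$ as $\epsilon\to0$. The variables $N_\fc$ have a range of dependence bounded in terms of $R$, so one more splitting into independent classes proves (i).

(ii) Take $R=4$, and let $g$ be supported in a unit ball. Suppose that all cells of scale $r$ meeting $\{t\}\times\operatorname{supp}g$ are good. Split $g$ into $O(r^{-3})$ pieces by a partition of unity at scale $r$. The normal form bounds the contribution of each piece by $Cr^2\|g\|_{C^1}$. Therefore
\[
\P\big(|\Phi(t)(g)|>C2^j\|g\|_{C^1}\big)\le C8^je^{-c2^j/\epsilon}.
\]
This gives $\|\Phi(t)(g)\|_{L^n}\le Cn\|g\|_{C^1}$. A partition of unity at scale $1$ gives the general case.
\end{proof}

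\section{Well-posedness and locality of stationary solutions}\label{sec:stat}

Let $\Phi,\Phi'$ solve conditioned equations, and put $w=\Phi-\Phi'$. Where the noises agree, we use the same auxiliary variables for both solutions, so that they have the same good cells and the same coefficients. Almost surely, every bounded set meets only finitely many bad cells. The term $S$ in \eqref{eq:nf} cancels in $w$. Hence $w$ is a continuous function in the interior of the region where the noises agree.

\begin{lemma}\label{lem:step}
There are absolute constants $\ell$ and $R$, and a dyadic $r_0\le1/2$, such that the following holds almost surely for small $\epsilon$. Let $z=(t,x)$, and suppose that the noises and the potentials agree in $B(x,5R)$. Put $K=\max_{z+\overline Q_R}|w|$.
\begin{description}
\item[(i)] If the unit cell containing $z$ is $R$-good, then $|w(z)|\le K/2$.
\item[(ii)] If $z$ lies in an $R$-good cell of scale $r\le r_0$, then
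\[
|w(z)|\le K/2\qquad\text{or}\qquad|w(z)|\le6\max_{B(x,R)}|w(t-r^2,\cdot)| .
\]
\end{description}
\end{lemma}

\begin{proof}
We may assume $K>0$. The proof has three steps.

\textbf{Step 1. The equation for the difference.}
Rescale by $r$, with $r=1$ in case (i), and move $z$ to the origin. Let $v,v'$ be the two normal forms, and set
\[
\hat w=\frac{v-v'}{rK},\qquad q=v^2+vv'+v'^2\ge0,\qquad g=\frac{r^2(f-f')}{K}.
\]
Then $w/K=(1+c_5)\hat w$, so $|\hat w|\le2$ on $Q_R$. The support of $\chi_y$ has diameter at most $4\ell$, and we take $4\ell\le1$. By \eqref{eq:adm} and \eqref{eq:force}, $|g|\le Mr^2$ on $Q_{R-1}$. Subtracting the two equations gives
\begin{equation}\label{eq:diff}
\begin{aligned}
\partial_t\hat w&=\Delta\hat w+(\theta_r-q)\hat w+g+\mathcal E,\\
\mathcal E&=\bb\cdot\nabla\hat w+\big(c_1+c_2(v+v')+c_3q\big)\hat w+c_4g .
\end{aligned}
\end{equation}
By Lemma~\ref{lem:schauder}, $\|\hat w\|_{5/4;z'+Q_1}\le C_{**}$ for $z'\in Q_{R-3}$. Here $C_{**}$ is absolute; in particular it depends on neither $\ell$ nor $R$. Consequently $\mathcal E=O(1/R)$ locally in $\cC^{-5/8}$. Now fix $\ell$ and $r_0$ so that also
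\[
4C_*\ell\le\tfrac1{20},\qquad10MC_{**}\ell\le\tfrac14,\qquad3Mr_0^2\le\tfrac18 .
\]

What remains is a deterministic statement about pairs of normal forms, and we prove it for large $R$ by contradiction. Take counterexamples with $R\to\infty$. Along a subsequence, $\hat w$ converges locally uniformly to a bounded function $u$ on $(-\infty,0]\times\R^3$ with $|u(0)|\ge1/2$. We may also assume that the bounded coefficients below converge weakly-$*$.

\textbf{Step 2. Proof of (i).}
For $\alpha\in[0,1]$, put $v^\alpha=\alpha v+(1-\alpha)v'$, and define $\Phi^\alpha$ in the same way. Then
\[
q=\int_0^13(v^\alpha)^2\,\d\alpha,\qquad
g=-\sum_y\chi_y\kappa_y\frac{w_y}{K},\qquad
\kappa_y=\int_0^1U_y''(\Phi^\alpha_y)\,\d\alpha\in[0,M].
\]
On any fixed compact set and for $x'\in\operatorname{supp}\chi_y$, the gradient bounds give, as $R\to\infty$,
\[
|\Phi^\alpha_y-v^\alpha(x')|\le4C_*\ell+o(1)\le0.1,\qquad
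|w_y/K-\hat w(x')|\le4C_{**}\ell+o(1).
\]
If $|\Phi^\alpha_y|\le0.8$, then $U_y''(\Phi^\alpha_y)\ge2$. Otherwise $|v^\alpha(x')|\ge0.7$. In both cases
\[
3v^\alpha(x')^2-1+U_y''(\Phi^\alpha_y)\ge\tfrac25 .
\]
Hence $p=q-1+\sum_y\chi_y\kappa_y\ge2/5$, and \eqref{eq:diff} becomes
\[
\partial_t\hat w=\Delta\hat w-p\hat w+\tilde g+\mathcal E,\qquad|\tilde g|\le4MC_{**}\ell+o(1).
\]
The limit $u$ is a bounded solution, for all negative times, of an equation of this form with $\mathcal E=0$. Apply the maximum principle from time $-T$ and let $T\to\infty$. This gives $|u(0)|\le\frac52\cdot4MC_{**}\ell\le\frac14$, a contradiction.

\textbf{Step 3. Proof of (ii).}
In this case the limit also satisfies $\sup|u(-1,\cdot)|\le|u(0)|/6$. Since $\theta_r-q\le1$, the maximum principle on $[-1,0]\times\R^3$ gives
\[
|u(0)|\le e\sup|u(-1,\cdot)|+eMr_0^2\le\tfrac12|u(0)|+\tfrac18 .
\]
This again contradicts $|u(0)|\ge1/2$.
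\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
Existence is Lemma~\ref{lem:exist}. We prove \eqref{eq:loc} for arbitrary solutions defined for all times. Pathwise uniqueness then follows by taking $\T=\T'$ and letting $d\to\infty$.

Let $d_0=6R$ and $n=\lfloor d/R\rfloor-5$. For a point $z$, let $r(z)$ be the largest dyadic $r\le r_0$ such that the cell of scale $r$ containing $z$ is good. Starting from $z_0=(t,x)$, Lemma~\ref{lem:step} produces points $z_{k+1}\in z_k+\overline Q_R$ for $0\le k<n$. Each step is of one of two types:
\begin{itemize}
\item[(I)] $|w(z_k)|\le\frac12|w(z_{k+1})|$;
\item[(II)] the unit cell of $z_k$ is bad, the time decreases by $r(z_k)^2$, and $|w(z_k)|\le6|w(z_{k+1})|$.
\end{itemize}
Let $A$ be the set of unit cells of $\R\times\T$ visited by $z_0,\dots,z_n$.

Charge each step of type (II) to a bad cell containing $z_k$. We choose the unit cell if $r(z_k)=r_0$, and the cell of scale $2r(z_k)$ otherwise. Time never increases along the chain. So a unit cell is charged at most $r_0^{-2}$ times, and any other cell at most $4\le r_0^{-2}$ times. The number $J$ of steps of type (II) therefore satisfies
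\[
J\le r_0^{-2}\sum_{\fc\in A}N_\fc .
\]
At the last point, the normal form gives $|w(z_n)|\le4C_*/r(z_n)\le4C_*r_0^{-1}2^{N_\fc}$, where $\fc$ is the unit cell of $z_n$. Thus, for an absolute $\lambda$,
\begin{equation}\label{eq:pull}
|w(z_0)|\le2^{-n}12^J|w(z_n)|\le C2^{-n}\exp\Big\{\lambda\sum_{\fc\in A}N_\fc\Big\}.
\end{equation}

The set $A$ has at most $n+1$ elements, and it belongs to a deterministic family of at most $K_1^n$ sets, where $K_1=K_1(R)$. Choose $p\ge1$ with $(2K_1)^{1/p}\le4/3$. Proposition~\ref{prop:exp}(i), applied with $p\lambda$, gives for small $\epsilon$
\[
\E\max_A\exp\Big\{\lambda\sum_{\fc\in A}N_\fc\Big\}\le\big(K_1^n2^{n+1}\big)^{1/p}\le2\,(4/3)^n .
\]
With \eqref{eq:pull}, this yields $\E|w(z_0)|\le C(2/3)^n$, which is \eqref{eq:loc}.
\end{proof}

\section{The skeleton equation and large deviation bounds}\label{sec:LD}

In this section $\Phi$ is the stationary process of [A1], unless stated otherwise. For a smooth, compactly supported control $h$ with $|h|\le1$, the skeleton equation is
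\begin{equation}\label{eq:skel}
\partial_tu=\Delta u+u-u^3+h .
\end{equation}
Its Cauchy problem on $\R^3$ has at most one bounded solution.

\begin{lemma}\label{lem:skel}
Let $\Phi_n$ be deterministic fields having $R_n$-normal forms at $(T,0)$, with $\theta=1$ and forcing $h$, where $R_n\to\infty$. Then, along a subsequence, $\Phi_n(t)\to u(t)$ in $\mathcal D'(\R^3)$ for every $t\le T$. The limit solves \eqref{eq:skel} on $(-\infty,T]\times\R^3$, and $|u|\le C_*$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:schauder}, the functions $v_n$ have a locally uniformly convergent subsequence. All terms of \eqref{eq:nf} that involve $\bb$, $S$ or some $c_i$ tend to zero.
\end{proof}

Consider events $E_y$, indexed by the sites and defined for every $\epsilon$ and every torus. We call the family \emph{rare} if there is $c>0$ such that
\[
\P\Big(\bigcap_{y\in D}E_y\Big)\le e^{-c|D|/\epsilon}
\]
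for all small $\epsilon$, all large tori and all sets $D$ of sites. It suffices to check this for sets $D$ whose points are separated by some fixed distance, since every set has such a subset of proportional size. A finite union of rare families is rare, because one of them must occur on a fixed fraction of $D$, and $D$ has only $2^{|D|}$ subsets. We have two examples:
\begin{itemize}
\item[(a)] for fixed $R$ and $T$, the events that the unit cell of $(T,y)$ is not $R$-good, by Proposition~\ref{prop:cells};
\item[(b)] for fixed $\bg\in C_c^\infty(\R^3;\R^3)$ and $\alpha>0$, the events $|\tau_y\Phi(0)(\dv\bg)|\ge\alpha$, by \eqref{eq:GD} applied to a sum of disjoint translates of a small multiple of $\pm\bg$.
\end{itemize}
Example (b) makes the field nearly constant on most boxes. The next lemma excludes the unstable constant $0$.

\begin{lemma}\label{lem:zero}
There is a weakly open neighbourhood $\cO_0$ of $0$ such that the events $\{\tau_y\Phi(0)\in\cO_0\}$ are rare.
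\end{lemma}

\begin{proof}
The idea is that, starting from $0$, a cheap control creates a gradient which \eqref{eq:GD} makes expensive.

Fix a nonzero $h\in C_c^\infty((0,1)\times\R^3)$ with $0\le h\le1$. Let $u$ be the bounded solution of \eqref{eq:skel} with $u(0)=0$. Then $u\ge0$ and $u(t)\in H^1(\R^3)$. By the hair-trigger theorem \cite{AW}, every solution of $\partial_tu=\Delta u+u-u^3$ with nonzero continuous initial data in $[0,1]$ tends to $1$ locally uniformly. By comparison and the Sobolev inequality,
\[
\|\nabla u(T)\|_{L^2}\ge c\|u(T)\|_{L^6}\to\infty\qquad\text{as }T\to\infty .
\]
Choose $T>1$ large and then $\bg\in C_c^\infty$ close to $-\nabla u(T)$ in $L^2$, so that
\[
\int u(T)\dv\bg\,\d x>\beta:=\tfrac12\|\bg\|_{L^2}^2+\|h\|_{L^2}^2+2 .
\]

Let $(g_i)$ be dense in $C_c^\infty(\R^3)$, and put $\cO^n=\{\phi:|\phi(g_i)|<1/n\text{ for }i\le n\}$. For some $n$, every field $\Psi$ with an $n$-normal form at $(T,0)$, with $\theta=1$ and forcing $h$, satisfies
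\begin{equation}\label{eq:imp}
\Psi(0)\in\cO^n\quad\Longrightarrow\quad\Psi(T)(\dv\bg)>\beta .
\end{equation}
Otherwise Lemma~\ref{lem:skel} would give a second bounded solution of \eqref{eq:skel} starting from $0$. Set $\cO_0=\cO^n$.

Let the points of $D$ be separated by a large fixed distance, and put $h_D=\sum_{y\in D}h(\cdot,\cdot-y)$. Define
\[
\frac{\d\Q}{\d\P}=\exp\Big\{\frac{\xi(h_D)}\sigma-\frac{\|h_D\|_{L^2}^2}{2\sigma^2}\Big\}.
\]
Under $\Q$, the triple $(\Phi,\xi-h_D/\sigma,h_D)$ is a solution. Since $h_D$ is supported at positive times, the law of $(\Phi(0),\xi-h_D/\sigma)$ under $\Q$ equals that of $(\Phi(0),\xi)$ under $\P$.

Let $E_y$ be the event that $\tau_y\Phi(0)\in\cO_0$ and the unit cell of $(T,y)$ is $n$-good. Let $E'$ be the event that $\tau_y\Phi(T)(\dv\bg)>\beta$ for all $y\in D$. By \eqref{eq:imp}, $\P(\bigcap_DE_y)\le\Q(E')$. By stationarity and \eqref{eq:GD},
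\[
\P(E')\le\exp\big\{-|D|(\|h\|_{L^2}^2+2)/\epsilon\big\}.
\]
The Cauchy--Schwarz inequality now gives
\[
\Q(E')\le\P(E')^{1/2}\exp\big\{|D|\,\|h\|^2_{L^2}/(4\epsilon)\big\}\le e^{-|D|/\epsilon}.
\]
So the $E_y$ are rare, and (a) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LD}]
The set $\cO_0$ contains all constants in some interval $[-s_0,s_0]$. Choose $T$ so that the flow of $\dot s=s-s^3$ carries every constant $s$ with $s_0\le|s|\le C_*$ into $\cO$ at time $T$. Let $(\bg_i)$ be dense in $C_c^\infty(\R^3;\R^3)$.

We claim that, for some $n$, every field $\Psi$ with an $n$-normal form at $(T,0)$, with $\theta=1$ and zero forcing, satisfies
\[
\Psi(0)\notin\cO_0\ \text{ and }\ \max_{i\le n}|\Psi(0)(\dv\bg_i)|<1/n\quad\Longrightarrow\quad\Psi(T)\in\cO .
\]
Otherwise Lemma~\ref{lem:skel} gives a solution $u$ of \eqref{eq:skel} with $h=0$ such that $|u|\le C_*$, $\nabla u(0)=0$, $u(0)\notin\cO_0$ and $u(T)\notin\cO$. By uniqueness, $u$ follows the ODE on $[0,T]$, which contradicts the choice of $T$.

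Hence $\{\tau_y\Phi(T)\notin\cO\}$ is contained in a finite union of events from (a), (b) and Lemma~\ref{lem:zero}, so this family is rare. Since $\Phi(T)$ has law $\mu_\T$, the theorem follows.
\end{proof}

\section{Exponential mixing of the labels}\label{sec:labels}

From now on $\epsilon$ is small and all tori are large. Constants may depend on $\ell$, but not on $\epsilon$ or on the torus.

\subsection{Definition of the labels}

Let $V(s)=M\sqrt{1+s^2}$ and $\epsilon'=\epsilon/\ell^3$. Let $\phi$ have law $\mu_\T$. Independently of $\phi$, let $\zeta_y$ be i.i.d.\ variables with density $Z_0^{-1}e^{-V/\epsilon'}$. The \emph{label} $\omega_y$ is the point of $[-0.9,0.9]$ nearest to $\phi_y+\zeta_y$. We write $+$ and $-$ for the two extreme labels.

Let $\pi$ be Lebesgue measure on $(-0.9,0.9)$ together with a unit mass at each endpoint. Given $\phi$, the labels are independent, and $\omega_y$ has density $a\mapsto e^{-V_a(\phi_y)/\epsilon'}$ with respect to $\pi$. Here
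\begin{gather*}
V_a(s)=V(a-s)+\epsilon'\log Z_0\qquad(|a|<0.9),\\
V_+(s)=V_-(-s)=-\epsilon'\log\Big(Z_0^{-1}\int_{0.9}^\infty e^{-V(a-s)/\epsilon'}\,\d a\Big).
\end{gather*}
By Bayes' formula, the law of $\phi$ given $\omega$ is $\mu_\T^U$ with $U_y=V_{\omega_y}$. We denote it by $\mu_\T^\omega$.

\begin{lemma}\label{lem:adm}
For small $\epsilon$, all the $V_a$ and their convex combinations are admissible.
\end{lemma}

\begin{proof}
We have $|V'|\le M$, $0<V''\le M$, and $V''\ge3$ on $[-1.7,1.7]$. This settles the case $|a|<0.9$.

For $V_+\ge0$, let $\mathbf E$ and $\mathbf{Var}$ refer to the density proportional to $e^{-V(a-s)/\epsilon'}$ on $\{a\ge0.9\}$. Then
\[
V_+'(s)=-\mathbf E\,V'(a-s),\qquad V_+''(s)=\mathbf E\,V''(a-s)-\frac1{\epsilon'}\mathbf{Var}\,V'(a-s).
\]
So $|V_+'|\le M$ and $V_+''\le M$. Moreover $V_+$ is convex, because the tail of a log-concave density is log-concave. If $|s|\le0.8$, then $V'(a-s)\ge V'(0.1)>2$, so $a-0.9$ is stochastically dominated by an exponential variable of mean $\epsilon'/2$. Hence the variance is $O(\epsilon'^2)$, and $V_+''(s)=V''(0.9-s)+O(\epsilon')\ge2$. The case of $V_-$ is symmetric, and the conditions \eqref{eq:adm} are convex.
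\end{proof}

Two sites are \emph{adjacent} if their distance in the maximum norm is $\ell$. Connectedness of sets of sites refers to this relation, and components and their diameters are taken in the periodic lift. A site is a \emph{defect} unless it and its $26$ neighbours all have label $+$, or all have label $-$. Let $\Omega^\pm$ be the event that every component of $\{y:\omega_y\neq\pm\}$ has diameter at most $L/10$.

\begin{lemma}\label{lem:peierls}
There is $c>0$ such that, for every set $D$ of sites,
\begin{equation}\label{eq:peierls}
\P(\text{all sites of $D$ are defects})\le e^{-c|D|/\epsilon}.
\end{equation}
The events $\Omega^+$ and $\Omega^-$ are disjoint, and $\P(\Omega^\pm)\to1/2$ as $L\to\infty$, uniformly in small $\epsilon$.
\end{lemma}

\begin{proof}
Let $\cO$ consist of the $\phi$ whose $27$ averages at the origin and its neighbours are all within $0.05$ of $1$, or all within $0.05$ of $-1$. If $y$ is a defect, then either $\tau_y\phi\notin\cO$, or $|\zeta_{y'}|\ge0.05$ for some $y'$ equal or adjacent to $y$. These families are rare, by Theorem~\ref{thm:LD} and by independence. This proves \eqref{eq:peierls}.

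A component of defects with diameter greater than $L/10$ contains a self-avoiding path of $\lfloor L/10\rfloor$ sites, and these sites are distinct on $\T$. By \eqref{eq:peierls}, such a path exists with probability at most $(L/\ell)^3(26e^{-c/\epsilon})^{\lfloor L/10\rfloor}$, which tends to $0$.

If there is no such component, apply Lemma~\ref{lem:top}(ii) to the defects. The resulting connected set $E$ contains no defect, so its labels are all $+$ or all $-$. Hence $\Omega^+$ or $\Omega^-$ occurs. On $\Omega^+$, the same lemma shows that the sites with label $+$ contain an unbounded connected set, so $\Omega^-$ fails. By symmetry the two events have equal probability.
\end{proof}

Write $\P^+=\P(\cdot\mid\Omega^+)$, so that $\P^+\le3\P$ for large $L$. On $\Omega^+$, every component $K$ of $\{\omega\ne+\}$ has a \emph{contour} $\gamma(K)\subset K$, defined before Lemma~\ref{lem:top}. It is a connected set of defects. If it has $n$ sites, then $K$ has at most $Cn^3$ sites, all within distance $n$ of any site of $\gamma(K)$. At most $C^n$ connected sets of $n$ sites contain a given site. In particular,
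\begin{equation}\label{eq:plus}
\P^+(\omega_0\ne+)\le\sum_{n\ge1}C^ne^{-cn/\epsilon}\le Ce^{-c/\epsilon}.
\end{equation}

\subsection{Exchanging two copies}

\begin{proposition}\label{prop:swap}
Let $\T,\T'$ be tori of side at least $L$. Let $\omega,\omega'$ be independent label fields on them, each with its law $\P^+$. Let $s,d\ge1$ satisfy $s+d\le L/20$. Suppose that $F$ depends only on the labels in $B(0,s)$, that $G$ depends only on the labels outside $B(0,s+d)$, and that $|F|,|G|\le1$. Then
\[
\big|\E\big[(F(\omega)-F(\omega'))\,G(\omega)\big]\big|\le Cs^3e^{-m_1d/4}.
\]
\end{proposition}

\begin{proof}
Put $B=B(0,s+d)$, viewed as a subset of both tori. We proceed in four steps.

\textbf{Step 1. The density of the labels.}
Order the sites of each torus so that those of $B$ come first, in a common order. Under $\P$, the labels have density
\[
W(\omega)=\mu_\T\Big(\exp\Big\{-\frac1{\epsilon'}\sum_yV_{\omega_y}(\phi_y)\Big\}\Big)
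\]
with respect to the product of the measures $\pi$. Let $\omega^{<y}$ agree with $\omega$ at the sites before $y$ and equal $+$ elsewhere, and define $\omega^{\le y}$ similarly. Then
\[
W(\omega)=W(+)\prod_{y:\,\omega_y\neq+}e^{h_y(\omega)},\qquad h_y(\omega)=\log\frac{W(\omega^{\le y})}{W(\omega^{<y})}.
\]
Let $U^\alpha$ be the family of potentials of $\omega^{<y}$, with the potential at $y$ replaced by $\alpha V_{\omega_y}+(1-\alpha)V_+$. Differentiating the logarithm of its partition function in $\alpha$ gives
\[
h_y(\omega)=-\frac1{\epsilon'}\int_0^1\mu_\T^{U^\alpha}\big((V_{\omega_y}-V_+)(\phi_y)\big)\,\d\alpha .
\]
The families $U^\alpha$ are admissible by Lemma~\ref{lem:adm}, and $V_{\omega_y}-V_+$ is $2M$-Lipschitz. By Theorem~\ref{thm:stat} (or by Proposition~\ref{prop:exp}(ii) when $k\le d_0+1$), changing the labels outside $B(y,k)$ changes $h_y$ by at most $C\epsilon^{-1}e^{-m_1k}$. If $B(y,k)\subset B$, the same bound holds when we also change the torus.

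\textbf{Step 2. Random ranges.}
For an integer $k\ge1$, let $h_{y,k}(\omega)$ be the infimum of $h_y$ over all label fields that agree with $\omega$ on $B(y,k)$. If $B(y,k)\subset B$, take the infimum over both tori. Then $h_{y,k}$ is nondecreasing in $k$ and equals $h_y$ for large $k$. Put $h_{y,0}=-\infty$.

Given $\omega$, attach independent ranges $k_y\ge1$ to the sites with $\omega_y\ne+$, according to
\[
\P(k_y\le k\mid\omega)=e^{h_{y,k}-h_y}.
\]
By Step 1,
\begin{equation}\label{eq:range}
\P(k_y\ge k\mid\omega)\le C\epsilon^{-1}e^{-m_1k}.
\end{equation}
Under $\P^+$, the joint density of the labels and ranges is proportional to
\begin{equation}\label{eq:joint}
\mathbf 1_{\Omega^+}(\omega)\prod_{y:\,\omega_y\ne+}\big(e^{h_{y,k_y}(\omega)}-e^{h_{y,k_y-1}(\omega)}\big).
\end{equation}
The factor at $y$ depends only on $k_y$ and on the labels in the ball $B(y,k_y)$. If this ball lies in $B$, the factor is the same function for both tori. We attach ranges to $\omega'$ in the same way, independently.

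\textbf{Step 3. The exchange.}
For a component $K$ of non-plus sites in either copy, call the union of the balls $B(y,k_y)$, $y\in K$, a \emph{grain}. Starting from $B(0,s)$, repeatedly add every grain of either copy that meets the current set. Let $\mathcal A$ be the event that this procedure never leaves $B$, and on $\mathcal A$ let $\mathcal K$ be the final set.

On $\mathcal A$, exchange the labels and ranges of the two copies at all sites of $\mathcal K$. Every grain is contained in $\mathcal K$ or disjoint from it, and different grains on the two sides of $\mathcal K$ do not have adjacent centres, since all ranges are at least $1$. So the exchange moves whole grains from one copy to the other, and it permutes the factors of the two products \eqref{eq:joint}. It preserves the two events $\Omega^+$, because each component that is moved has diameter at most $L/10$. It also preserves $\mathcal A$ and $\mathcal K$. Hence it is a measure-preserving involution of $\mathcal A$.

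The exchange interchanges $F(\omega)$ and $F(\omega')$, and it does not change $G(\omega)$. The contribution of $\mathcal A$ to the expectation therefore vanishes, and it remains to bound $\P(\mathcal A^c)$.

\textbf{Step 4. Chains of grains.}
On $\mathcal A^c$ there is a chain of distinct grains, numbered $1,\dots,j$, such that consecutive grains meet, the first meets $B(0,s)$, and only the last is not contained in $B$. Let the $i$-th grain have contour $\gamma_i$ with $n_i$ sites, and largest range $k_i$. Put $t_i=n_i+k_i$ and mark a site $y_i\in\gamma_i$. The grain lies in $B(y_i,t_i)$, so $2\sum_it_i\ge d$.

Given the $n_i$ and $k_i$, there are at most $Cs^3t_1^3$ choices of $y_1$, then $Ct_{i-1}^3t_i^3$ choices of each further $y_i$, and $C^{n_i}$ choices of $\gamma_i$ and of its copy. Contours in the same copy are disjoint, and the ranges are independent given the labels. By \eqref{eq:peierls} and \eqref{eq:range}, each choice occurs with probability at most
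\[
9\prod_{i=1}^je^{-cn_i/\epsilon}\,Cn_i^3\epsilon^{-1}e^{-m_1k_i}.
\]
Multiply by $e^{-m_1d/4}\prod_ie^{m_1t_i/2}\ge1$ and sum. We obtain
\[
\P(\mathcal A^c)\le Cs^3e^{-m_1d/4}\sum_{j\ge1}\beta_\epsilon^j,\qquad
\beta_\epsilon=\frac1\epsilon\sum_{n,k\ge1}C^n(n+k)^9e^{-cn/\epsilon-m_1k/2}.
\]
For small $\epsilon$ we have $\beta_\epsilon\le1/2$, which completes the proof.
\end{proof}

\section{Pure phases and the mass gap}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu^\pm_\T$ be the law of $\phi$ given $\Omega^\pm$, so that $\mu^+_\T=\E^+\mu^\omega_\T$. By Lemma~\ref{lem:peierls}, the total variation distance between $\mu_\T$ and $\frac12(\mu_\T^++\mu_\T^-)$ tends to $0$. Since $\mu^+_\T\le3\mu_\T$, Proposition~\ref{prop:exp}(ii) gives
\begin{equation}\label{eq:mom}
\|\phi(g)\|_{L^n(\mu^+_\T)}\le Cn\|g\|_* .
\end{equation}
Let $F,G$ be local functions whose test functions are supported in $B(0,s_0)$.

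\textbf{Step 1. Convergence.}
By Theorem~\ref{thm:stat} and Remark~\ref{rem:glue}, $\mu^\omega_\T(F)$ is within $C_Fe^{-m_1d}$ of a bounded function of the labels in $B(0,s_0+d)$. To obtain this function, replace all other labels by $+$. The same function can be used for two tori of side at least $L$, provided that $d\le L/4$. Take $d=L/100$ and apply Proposition~\ref{prop:swap} with $G=1$. For large $L$ this gives
\[
|\mu^+_\T(F)-\mu^+_{\T'}(F)|\le C_FL^3e^{-m_1L/400}.
\]
Thus the characteristic functionals of $\mu_\T^+$ converge on $C_c^\infty$. By \eqref{eq:mom} they are equicontinuous on $\mathcal S$. So $\mu_\T^+$ converges weakly to a probability measure $\mu^+$ on $\mathcal S'$, which satisfies \eqref{eq:mom} and is invariant under $\ell\Z^3$. Let $\mu^-$ be its image under $\phi\mapsto-\phi$. This proves (i).

\textbf{Step 2. Clustering.}
Let $|x|$ be large, and put $d=|x|/5$ and $G_x=G\circ\tau_x$. The balls $B_1=B(0,s_0+d)$ and $B_2=B(x,s_0+d)$ are at distance greater than $d$. Take $L$ much larger than $|x|$, and fix $\omega$.

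Let $\Phi$ be the stationary solution with law $\mu^\omega_\T$. For $i=1,2$, let $\Phi^i$ be a copy whose noise agrees with that of $\Phi$ on $\R\times B_i$ and is resampled elsewhere. The noises of $\Phi^1$ and $\Phi^2$ are independent. So are $\Phi^1$ and $\Phi^2$, in the coupling of Remark~\ref{rem:glue}. Using \eqref{eq:loc} to replace $F(\Phi)$ by $F(\Phi^1)$ and $G_x(\Phi)$ by $G_x(\Phi^2)$, we get
\[
\big|\mu^\omega_\T(FG_x)-\mu^\omega_\T(F)\mu_\T^\omega(G_x)\big|\le C_{F,G}\,e^{-m_1d}.
\]
Next approximate $\mu^\omega_\T(F)$ and $\mu^\omega_\T(G_x)$ by functions of the labels in $B_1$ and in $B_2$, as in Step 1. Proposition~\ref{prop:swap} with $\T'=\T$ bounds their covariance under $\P^+$ by $C_{F,G}\,d^3e^{-m_1d/4}$. Add the two bounds and let $L\to\infty$. This proves (iii) with $m=m_1/25$.

\textbf{Step 3. Magnetization.}
By \eqref{eq:plus} and the concentration of $\zeta_0$, the $\P^+$-probability that $\phi_0>0$ tends to $1$ as $\epsilon\to0$. Theorem~\ref{thm:LD} then shows that $\phi_0\to1$ in $\mu^+$-probability. With \eqref{eq:mom}, we obtain
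\[
\bar\phi_\epsilon:=\mu^+(\phi_0)\to1 .
\]
In particular $\bar\phi_\epsilon>0$ and $\mu^+\ne\mu^-$ for small $\epsilon$.

\textbf{Step 4. Euclidean invariance.}
The measure $\mu=\frac12(\mu^++\mu^-)$ is translation invariant, since each $\mu_\T$ is. Let $O$ be an orthogonal matrix with rational entries, and let $L\to\infty$ through multiples of a common denominator. Then $O$ maps the measure on $\R^3/L\Z^3$ to the measure on $\R^3/LO\Z^3$, and both converge to $\mu$ by (i). Rational matrices are dense in $O(3)$. Hence $\mu$ is invariant under the whole Euclidean group.

By (iii), $\mu^+$ and $\mu^-$ are ergodic under $\ell\Z^3$. So they are the only $\ell\Z^3$-invariant ergodic probability measures that are absolutely continuous with respect to $\mu$. Every translate of $\mu^+$ is such a measure, and by continuity in the translation it equals $\mu^+$. This also proves (ii). The image of $\mu^+$ under an orthogonal map is therefore translation invariant and mixing, and it is bounded by $2\mu$. It has positive mean, so it too equals $\mu^+$.

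\textbf{Step 5. The axioms and the gap.}
Let $\Theta$ be the reflection in $\{x_1=0\}$. By [A3], $\mu$ is reflection positive. Put
\[
A_n=\frac1n\sum_{k=1}^n\phi_{(k,0,0)},
\]
which depends only on the field in $\{x_1>0\}$. By the ergodic theorem, $A_n$ and $\Theta A_n$ both tend to $\pm\bar\phi_\epsilon$, $\mu^\pm$-almost surely. Choose a bounded Lipschitz function $\psi$ with $\psi(\bar\phi_\epsilon)=1$ and $\psi(-\bar\phi_\epsilon)=0$. For a real local function $F$ supported in $\{x_1>0\}$,
\[
\mu^+(F\,\Theta F)=2\lim_{n\to\infty}\mu\big(F\psi(A_n)\,\Theta(F\psi(A_n))\big)\ge0 .
\]
So $\mu^+$ is reflection positive.

By \eqref{eq:mom} and H\"older's inequality,
\[
\big|\mu^+\big(\phi(g_1)\cdots\phi(g_n)\big)\big|\le C^nn!\prod_{i=1}^n\|g_i\|_*,
\]
which is the growth condition of \cite{OS}. By truncation, the moment bounds also extend reflection positivity and the cluster property from local functions to polynomials. The moments are symmetric, and they are Euclidean invariant by Step 4. Thus all the axioms hold.

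Finally, let $\mathsf H\ge0$ be the reconstructed Hamiltonian, and let $\hat F$ denote the vector associated with a local function $F$ supported in $\{x_1>0\}$. The vacuum is $\hat1$. If $\mu^+(F)=0$, then (iii) gives
\[
\langle\hat F,e^{-t\mathsf H}\hat F\rangle=\mu^+\big(\Theta F\cdot F\circ\tau_{(t,0,0)}\big)\le C_Fe^{-mt}.
\]
So the spectral measure of $\hat F$ is carried by $[m,\infty)$. These vectors span a dense subspace of the orthogonal complement of $\hat1$. This proves (iv) for $\mu^+$, and the statements for $\mu^-$ follow by symmetry.
\end{proof}

\appendix
\section{Analysis tools}\label{sec:app}

\subsection{The Jagannath--Perkowski transformation}

The change of variables below is due to \cite{JP}. We recall it in order to make two features explicit: it is a pointwise identity, and its coefficients are small when the noise is small.

Fix $R$, and work on the torus $(\R/10R\Z)^3$ with noise strength $\sigma$. Put $\cL=\partial_t-\Delta+1$, and let $\prec$ and $\circ$ denote the paraproduct and the resonant product. Omitting the index $\delta$, let $X,Y,Z$ be the stationary solutions of
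\[
\cL X=\sigma\xi_\delta,\qquad\cL Y=X^3-3aX,\qquad\cL Z=X_2:=X^2-a,
\]
where $a=\E X^2$. Put $b=\E[ZX_2]$. We use the following standard fact \cite{CC,MWX,JP}.

\begin{enumerate}
\item[{[A4].}] For every $\kappa>0$ and on every compact time interval, the vector
\[
\mathbb X=\big(X,\ X_2,\ Y,\ Z,\ Y\circ X,\ Z\circ X_2-b,\ |\nabla Z|^2-b,\ Y\circ X_2-3bX\big)
\]
converges in every $L^p(\P)$ as $\delta\to0$. Its components converge in $C_t\cC^{\alpha-\kappa}$, with $\alpha=-\frac12,-1,\frac12,1,0,0,0,-\frac12$ respectively, and $Y,Z$ also converge in $C_t^{1/8}L^\infty$. The differences $a/\sigma^2-\mathfrak a/\delta$ and $b/\sigma^4-\mathfrak b\log(1/\delta)$ have finite limits.
\end{enumerate}

\begin{lemma}\label{lem:JP}
Let $|\theta|\le1$. For each $\delta$ there are coefficients on $[-9R^2,0]\times\R^3$, depending only on $\theta$ and the noise, with the following properties. On any cylinder in this set on which $\Phi_\delta$ solves \eqref{eq:moll} with $1$ replaced by $\theta$, it satisfies \eqref{eq:nf} with forcing $f_\delta$. As $\delta\to0$, the coefficients converge in probability in the norms that define their size, and $c_5$ is continuous. For every $\eta>0$ there is $c=c(R,\eta)>0$ such that, for small $\sigma$, the limit has size less than $\eta$ with probability at least $1-e^{-c/\sigma^2}$.
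\end{lemma}

\begin{proof}
Write the equation as
\[
\cL\Phi=-\Phi^3+(3a-9b+\tilde\theta)\Phi+f+\sigma\xi_\delta,\qquad\tilde\theta=\theta+1+O_R(\sigma^2).
\]
Then $u=\Phi-X+Y$ satisfies
\[
\cL u=-3X_2(u-Y)-3X(u-Y)^2-(u-Y)^3+(\tilde\theta-9b)(X-Y+u)+f .
\]
Put
\[
F=e^{3Z}Y,\qquad P=3e^{3Z}(X_2Y-3bX-3bY).
\]
Let $H$ solve $\cL H=P$ with $H(-9R^2-1)=0$, and put $N=\nabla Z\cdot\nabla H-3bF$. By the product rule, $v=e^{3Z}u-H$ satisfies
\begin{align*}
\cL v={}&-6\nabla Z\cdot\nabla v-6N+\big(9(|\nabla Z|^2-b)-3Z+\tilde\theta\big)(v+H)\\
&+e^{3Z}\big(-3X(u-Y)^2-(u-Y)^3+\tilde\theta(X-Y)+f\big).
\end{align*}
Substituting $u=e^{-3Z}(v+H)$ gives \eqref{eq:nf} with
\begin{gather*}
\bb=-6\nabla Z,\qquad S=X-Y+e^{-3Z}H,\\
c_3=1-e^{-6Z},\qquad c_4=e^{3Z}-1,\qquad c_5=e^{-3Z}-1 .
\end{gather*}
Apart from the constant $\tilde\theta-\theta-1$, every term of $c_0,c_1,c_2$ is a product of two factors. One factor is a polynomial in $H$ and $e^{\pm3Z}$. The other is one of
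\[
X,\quad XY,\quad XY^2,\quad Y,\quad Y^2,\quad Y^3,\quad Z,\quad H,\quad N,\quad|\nabla Z|^2-b .
\]

Write $\mathcal R_\alpha$ for any term that is a continuous function of $\mathbb X$, vanishes at $\mathbb X=0$, and takes values in $C_t\cC^{\alpha-C\kappa}$. The paralinearization and commutator lemmas of \cite{GIP} give
\[
Y^2\circ X=2Y(Y\circ X)+\mathcal R_{1/2},\qquad
F\circ X_2=e^{3Z}(Y\circ X_2)+3F(Z\circ X_2)+\mathcal R_{1/2}.
\]
So $XY$ and $XY^2$ are of the form $\mathcal R_{-1/2}$, and $P=3F\prec X_2+\mathcal R_{-1/2}$. Commuting $\cL^{-1}$ with the paraproduct, by means of the time regularity of $F$, we get on $[-9R^2,0]$
\[
H=3F\prec Z+\mathcal R_{5/4},\qquad\nabla Z\circ\nabla H=3F(\nabla Z\circ\nabla Z)+\mathcal R_{1/4}.
\]
Hence $H=\mathcal R_1$ and $N=\mathcal R_0$. For small $\kappa$, all the coefficients are therefore continuous functions of $\mathbb X$ and $\tilde\theta-\theta-1$, and they vanish when both are zero. This proves the convergence.

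Each component of the limit of $\mathbb X$ equals $\sigma^n$ times a fixed Banach space valued Wiener chaos of order at most $n$, for some $n\le5$. By hypercontractivity, its norm exceeds a fixed $\eta'>0$ with probability at most $Ce^{-c/\sigma^2}$. Continuity at zero gives the last claim.
\end{proof}

\subsection{Boundaries of lattice sets}

Adjacency in $\ell\Z^3$ is as in Section~\ref{sec:labels}. We use the boundary connectivity theorem \cite{Ti}: if a finite set and its complement are both connected, then the inner and the outer vertex boundaries of the set are both connected.

For a finite connected set $K$, its \emph{hull} $\hat K$ is the complement of the infinite component of $K^c$. Its \emph{contour} $\gamma(K)$ is the inner boundary of $\hat K$.

\begin{lemma}\label{lem:top}
\begin{description}
\item[(i)] The contour $\gamma(K)$ is a connected subset of $K$, and its convex hull contains $\hat K$.
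\item[(ii)] Suppose that all components of $D\subset\ell\Z^3$ have diameter at most $d$. Then there is an unbounded connected set $E\subset D^c$ such that all components of $E^c$ have diameter at most $d$.
\end{description}
\end{lemma}

\begin{proof}
(i) Both $\hat K$ and its complement are connected, so $\gamma(K)$ is connected. A finite component of $K^c$ is not adjacent to the infinite one, so $\gamma(K)\subset K$. Every extreme point of the convex hull of $\hat K$ lies in $\gamma(K)$.

(ii) The hulls of two components of $D$ are either nested, or disjoint and non-adjacent. By (i), they have diameter at most $d$. Let $E$ be the complement of their union. The components of $E^c$ are the maximal hulls, and their outer boundaries lie in $E$; in particular $E$ is unbounded. A path between two points of $E$ can be rerouted around each maximal hull that it meets, along the outer boundary of that hull. Hence $E$ is connected.
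\end{proof}

\end{document}
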